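\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Blowup for incompressible elastic equations]{Finite-time blowup for incompressible neo-Hookean elastic equations from smooth data in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

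\begin{abstract}
We prove that the incompressible neo-Hookean equations, without external force, have solutions which start from smooth compactly supported data on $\R^n$ and become singular in finite time. Here $n$ is any sufficiently large multiple of four; for periodic data, every sufficiently large dimension is allowed. The velocity remains bounded and the deformation gradient remains close to the identity. The vorticity grows like $(T-t)^{-1}$, and the $H^{s+1}\times H^s$ norm diverges exactly when $s\geq \frac n2$. The proof rests on two observations. First, the system contains spherically symmetric wave maps into $\mathbb S^2$ as an exact subsystem. Second, in high dimensions a cubic resonance at a complex value of the similarity variable produces a smooth, rotating self-similar wave map of this kind. The dimensions two and three remain open.
\end{abstract}

\maketitle

\section{Introduction}
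We ask whether a smooth motion of an incompressible neo-Hookean body must stay smooth for all time, and we show that in high dimensions the answer is no. We begin with the equations, in the form used in \cite{AK,Zhang}.

\subsection{The motion in Lagrangian coordinates}
Let $\bx(t,\by)=\by+\bU(t,\by)$ be the position of the particle $\by\in\R^n$. Write $\bv=\partial_t\bx$ and $\bF=\nabla_y\bx$. The stored energy $\frac12\operatorname{tr}(\bF^{\mathrm T}\bF)$ and the volume constraint lead to
\begin{equation}\label{EL}
\begin{cases}
\partial_t^2\bU-\Delta_y\bU+\nabla_x p=0,\\
\det(I+\nabla_y\bU)=1,
\end{cases}
\end{equation}
with data
\begin{equation}\label{data}
(\bU,\partial_t\bU)|_{t=0}=(\bU_0,\bv_0)\in H^{s+1}(\R^n)\times H^s(\R^n).
\end{equation}
The scaling $\bU\mapsto\lambda^{-1}\bU(\lambda t,\lambda\by)$ makes $s_c=\frac n2$ the critical exponent. The conserved energy corresponds to $s=0$, so the problem is supercritical.

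\subsection{The dynamics in Euler coordinates}
As functions of $(t,\bx)$, the velocity, the columns $\bar\bF_a$ of the deformation gradient and the pressure satisfy
\begin{equation}\label{EE}
\begin{cases}
\partial_t\bar\bv+\bar\bv\cdot\nabla\bar\bv+\nabla\bar p=\sum_a\bar\bF_a\cdot\nabla\bar\bF_a,\\
\partial_t\bar\bF_a+\bar\bv\cdot\nabla\bar\bF_a=\bar\bF_a\cdot\nabla\bar\bv,\\
\operatorname{div}\bar\bv=\operatorname{div}\bar\bF_a=0.
\end{cases}
\end{equation}
The $L^2$ estimate for the difference of two solutions of \eqref{EE} gives uniqueness when $s>\frac n2+1$. To disprove global regularity it is therefore enough to exhibit one smooth solution which becomes singular.

\subsection{Previous results}
For small, smooth, localized data, global existence is due to Sideris--Thomases \cite{ST} in 3D. In 2D it is due to Lei \cite{Lei} and Wang \cite{Wang}, after the almost global result of Lei--Sideris--Zhou \cite{LSZ}. Andersson and Kapitanski \cite{AK} began the low regularity theory. H.~Zhang \cite{Zhang} found a null form of wave-map type in \eqref{EL} and obtained local well-posedness for $n=2,3$ when $s>\frac{n+1}2$, and for small data when $s>\frac n2$. Z.~Zhang and Zhou \cite{ZZ} then proved global well-posedness for small data in $\dot B^{n/2+1}_{2,1}\times\dot B^{n/2}_{2,1}$, in every dimension $n\geq2$.

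These results leave open whether large smooth solutions are global. For the incompressible Euler equations, blowup from smooth data is the subject of the recent preprints \cite{OA,Zheng,ABC}. They do not cover \eqref{EE}, where the elastic stress never vanishes. To our knowledge, no unforced blowup for \eqref{EL} from smooth finite-energy data was known in any dimension.

The null form of \cite{Zhang} suggests a comparison with wave maps. In dimensions $d\geq3$, corotational wave maps blow up in a self-similar way, see Shatah \cite{Shatah} and Bizo\'n--Biernat \cite{BB}. We shall turn the comparison into an exact reduction, using a time-dependent, quaternionic version of the generalised twists of Shahrokhi-Dehkordi and Taheri \cite{SDT}. The reduction only accepts wave maps of the form $\phi(t,|\by|)$, which excludes the corotational examples. For $d=2$ such maps are globally regular, by Christodoulou--Tahvildar-Zadeh \cite{CT} and Struwe \cite{Struwe}. We know of no earlier singular example with values in a sphere, and most of the paper is spent on constructing one.

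Several of our tools have precedents. Self-similarity up to a rotation appears in Hirschmann--Eardley \cite{HE}. Discretely self-similar blowup for other wave equations was obtained by Glogi\'c--Hilditch--Wallauch \cite{GHW} and, with computer assistance, by Cadiot--Ionescu--Palasek \cite{CIP}. As in \cite{CIP}, we impose smoothness at the light cone by working with analytic functions. Detecting a solvability condition by going into the complex plane is the idea of Kruskal--Segur \cite{KS}. Normal forms and passage through resonance are classical, see \cite{Arnold}. Our proof uses no computer assistance.

\subsection{Statement of the results}
The main result is the following.

\begin{theorem}\label{thm1}
There are $n_0\in4\mathbb N$ and $C>0$ with the following property. For every $n\geq n_0$ divisible by $4$, there exist $T\in(0,1)$ and a solution $(\bU,p)$ of \eqref{EL} which is $C^\infty$ on $([0,T]\times\R^n)\setminus\{(T,0)\}$, vanishes for $|\by|\geq1$, and satisfies:
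\begin{enumerate}
\item[(i)] $\bx(t,\cdot)$ is a diffeomorphism for $t<T$, the velocity is bounded, and $|\bF-I|\leq Cn^{-1/24}$;
\item[(ii)] the matrix $\nabla\bar\bv(t,0)$ is skew-symmetric, and $|\nabla\bar\bv(t,0)|=c_n(T-t)^{-1}$ with $c_n>0$;
\item[(iii)] for some $\lambda\in(0,1)$, we have $\bx(T-\lambda\tau,\lambda\by)=\lambda\bx(T-\tau,\by)$ whenever $0\leq\tau\leq T$ and $|\by|\leq\frac14$;
\item[(iv)] as $t\to T$, the norm $\|\bU(t)\|_{H^{s+1}}+\|\bv(t)\|_{H^s}$ stays bounded if $s<\frac n2$ and tends to infinity if $s\geq\frac n2$.
\end{enumerate}
In particular, some data $\bU_0,\bv_0\in C_c^\infty(\R^n)$ lead to blowup in finite time.
\end{theorem}

\begin{remark}
Thus the smallness assumption in the global theorem of \cite{ZZ} cannot be removed in these dimensions. By (i), uniform bounds on $\bv$, $\bF$ and $\bF^{-1}$ do not give a continuation criterion.
\end{remark}

\begin{remark}
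We do not compute $n_0$, and we prove nothing about $n=2,3$. Our reduction needs two anticommuting complex structures on $\R^n$, and our profile needs $n$ to be large.
\end{remark}

The second result supplies the singularity. It concerns maps $\phi(t,r)\in\mathbb S^2\subset\R^3$ which solve the spherically symmetric wave maps equation on $\R^{1+d}$,
\begin{equation}\label{WM}
\phi_{tt}-\phi_{rr}-\frac{d-1}r\phi_r=-(|\phi_t|^2-|\phi_r|^2)\phi .
\end{equation}
We use the stereographic coordinate $z\in\C$, so that
\begin{equation}\label{stereo}
\phi=(1+|z|^2)^{-1}\big(1-|z|^2,\ 2\operatorname{Re}z,\ 2\operatorname{Im}z\big).
\end{equation}

\begin{theorem}\label{thm2}
For every sufficiently large $d$ there are $\alpha=\frac12\sqrt d+O(1)$, $E>0$ and $f\in C^\infty([0,1];\C)$ with $f(0)=1$ such that
\begin{equation}\label{ansatz}
z=\sqrt E\,(\tau+r)^{i\alpha}f\Big(\frac r{\tau+r}\Big),\qquad\tau=T-t,
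\end{equation}
defines a wave map which is smooth on $((-\infty,T]\times\R^d)\setminus\{(T,0)\}$. Moreover $|z|+r|z_r|\leq Cd^{-1/24}$, with $C$ independent of $d$.
\end{theorem}

\begin{remark}
The profile has to be smooth both at the center and on the light cone, which is impossible for the linear equation. We look for a profile that is holomorphic in a complex sector, and we study it on the boundary of the sector, where it oscillates. Regularity at the center selects one of two WKB waves, while a turning point requires both, with equal amplitudes. Between the center and the turning point there is exactly one cubic resonance, at which the first wave generates the second. We choose $E$ and $\alpha$ so that the generated wave has the required size and phase.
\end{remark}

The third result treats periodic bodies, where no divisibility condition is needed. It also allows a constant prestrain, $\bx=A\by+\bU$ with $\det A=1$.

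\begin{theorem}\label{thm3}
For every $N\geq n_0$, system \eqref{EL} has a smooth solution on $\mathbb T^N=(\R/2\pi\mathbb Z)^N$ which blows up at a time $T<1$. If $N>n_0$, then for every $\lambda\in(0,1)$ there is a diagonal prestrain $A_\lambda$ for which blowup at the same time $T$ occurs from periodic data $(\bU_0,\bv_0)$ of size $O(\lambda)$ in every $C^k$ norm.
\end{theorem}

\subsection{Notations}
For a matrix, $|\cdot|$ is the operator norm. Complex powers are principal. We put $\varepsilon_1=1$ and $\varepsilon_2=-1$. The letters $c,C$ denote positive constants independent of $d$. Let
\[
\Omega=\{\eta=(1+\zeta)^{-1}:\ \zeta\neq0,\ |\arg\zeta|<\pi/4\}.
\]
This is the intersection of two discs. It has corners at $0$ and $1$ and contains $(0,1)$. We write $\cA^k$ for the Banach space of holomorphic functions on $\Omega$ whose derivatives of order at most $k$ extend continuously to $\overline\Omega$. The embedding $\cA^2\subset\cA^1$ is compact. Finally, $f^*(\eta)=\overline{f(\bar\eta)}$.

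\subsection{Organization of the paper}
Section \ref{sec2} reduces \eqref{EL} to an ordinary differential equation and proves an a priori estimate for it, Proposition \ref{main}. Section \ref{sec3} combines this estimate with a degree argument and proves the three theorems.

\section{Preliminaries}\label{sec2}

\subsection{Reformulations of system \eqref{EL}}
Let $n$ be divisible by $4$. Left multiplication by two of the imaginary units on $\mathbb H^{n/4}=\R^n$ gives skew matrices $J_1,J_2$ with $J_1^2=J_2^2=-I$ and $J_1J_2=-J_2J_1$. For $a=(a_0,a_1,a_2)\in\R^3$ put $Q(a)=a_0I+a_1J_1+a_2J_2$. Then
\begin{equation}\label{cliff}
Q(a)\by\cdot Q(b)\by=(a\cdot b)|\by|^2 ,
\end{equation}
so $Q$ maps $\mathbb S^2$ into $SO(n)$.

\begin{lemma}\label{red}
Let $\phi$ be a smooth solution of \eqref{WM} with $d=n+2$, even in $r$ and equal to $(1,0,0)$ for $r\geq1$. Then
\begin{equation}\label{twist}
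\bx=Q(\phi(t,|\by|))\by,\qquad\bar p(t,\bx)=-\int_{|\bx|}^\infty r(|\phi_t|^2-|\phi_r|^2)\,dr
\end{equation}
is a smooth solution of \eqref{EL}. Each $\bx(t,\cdot)$ is a diffeomorphism, and $\bU$ and $p$ vanish for $|\by|\geq1$.
\end{lemma}

\begin{proof}
A smooth even function of $r$ is a smooth function of $r^2$, so $\bx$ and $\bar p$ are smooth. Since $|\bx|=|\by|=r$, the inverse map is $\by=Q(\phi(t,|\bx|))^{\mathrm T}\bx$. We have
\begin{equation}\label{F}
\bF=Q(\phi)+r^{-1}Q(\phi_r)\by\otimes\by ,
\end{equation}
and \eqref{cliff} gives $\det\bF=1+r\,\phi\cdot\phi_r=1$. Finally,
\[
(\partial_t^2-\Delta_y)\bx=Q\Big(\phi_{tt}-\phi_{rr}-\frac{n+1}r\phi_r\Big)\by=-(|\phi_t|^2-|\phi_r|^2)\bx=-\nabla_x\bar p.\qedhere
\]
\end{proof}

\subsubsection*{The profile equation}
In the coordinate \eqref{stereo}, equation \eqref{WM} reads
\begin{equation}\label{zeq}
z_{\tau\tau}-z_{rr}-\frac{d-1}rz_r=\frac{2\bar z}{1+|z|^2}(z_\tau^2-z_r^2).
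\end{equation}
Let $\eta=r/(\tau+r)$, so that $\zeta=\tau/r$. For $z$ as in \eqref{ansatz},
\begin{align*}
z_r-z_\tau&=\sqrt E(\tau+r)^{i\alpha-1}f',\\
z_r+z_\tau&=\sqrt E(\tau+r)^{i\alpha-1}\big(2i\alpha f+(1-2\eta)f'\big).
\end{align*}
Hence \eqref{zeq} becomes $L_\alpha f=N(f)$, where
\begin{align*}
L_\alpha f&=(1-2\eta)f''+2(i\alpha-1)f'+\frac{d-1}\eta\big(i\alpha f+(1-\eta)f'\big),\\
N(f)&=\frac{2Ef^*}{1+Eff^*}\,f'\big(2i\alpha f+(1-2\eta)f'\big).
\end{align*}
The center is $\eta=0$, the light cone is $\eta=\frac12$, and the singular time is $\eta=1$. We use the parameters
\begin{equation}\label{par}
h=\frac1{2\alpha},\qquad\beta=\frac{4\alpha^2}d,\qquad\sigma=\frac{4\alpha}d=2\beta h,\qquad E=K\sqrt h ,
\end{equation}
with $K$ and $\alpha-\frac12\sqrt d$ bounded. Thus $h\to0$ and $\beta=1+O(h)$ as $d\to\infty$.

Put $\xi_0=e^{i\pi/4}\sigma^{-1/2}$ and $\xi=\xi_0\zeta$, that is, $\eta=\xi_0/(\xi+\xi_0)$. Then $\Omega$ corresponds to $0<\arg\xi<\frac\pi2$, and $0\leq\xi\leq\infty$ is one of the two arcs of $\partial\Omega$. On this arc we define
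\[
\lambda_\pm=\xi\pm\sqrt{\xi^2-1}\quad(\xi\geq1),\qquad\nu_\pm=\xi\pm\sqrt{\xi^2+1}\quad(\xi\geq0).
\]
Let $\Phi_\pm$ and $\Psi_\pm$ be the primitives of $\lambda_\pm$ and $\nu_\pm$ such that $\Phi_+(1)=\Phi_-(1)$, $\Psi_+(0)=0$, and
\[
\Phi_--\tfrac12\log\xi\to0,\qquad\Psi_-+\tfrac12\log\xi\to0\qquad(\xi\to\infty).
\]

\subsubsection*{An auxiliary problem}
For the degree argument we embed the profile equation in the family
\begin{equation}\label{aux}
L_\alpha f=\theta N(f)+\mu g,\qquad f(0)=\kappa ,
\end{equation}
with parameters $\theta,\kappa\in[0,1]$ and unknowns $f\in\cA^2$, $\mu\in\C$. In the end we shall have $\theta=\kappa=1$ and $\mu=0$. The function $g$ is chosen to be concentrated at the boundary point $\xi=2$:
\begin{gather*}
g=\frac{e^{i\Phi_+(2)/h}\,2^{-i\alpha}}{i\sigma h^{3/2}}\,\frac{(1-\eta)^{i\alpha}}{\eta^2}\,\chi(\xi^2),\\
\chi(x)=\frac x{(x+i)^2}\exp\Big(-\frac{c_0}h\,\frac{x-4}{x-4+i}\Big),\qquad c_0=\frac{7+4\sqrt3}{16}.
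\end{gather*}
The function $\chi$ is holomorphic on $\operatorname{Im}x\geq0$, vanishes at $0$, and has a simple zero at infinity. So $g\in\cA^0$, and $g$ depends continuously on $\alpha$.

\subsubsection*{The system on the boundary}
For real $\xi\geq0$ set
\begin{gather*}
Z=(\xi+\xi_0)^{i\alpha}f,\quad W=(\xi+\xi_0)^{-i\alpha}f^*,\quad P=-ih\partial_\xi Z,\quad R=-ih\partial_\xi W,\\
\bZ=(Z,P),\qquad\bW=(W,R),\qquad Y=(\bZ,\bW).
\end{gather*}
So $Z$ records $f$ on one arc of $\partial\Omega$, and $W$ records $f$ on the other. For $z=r^{i\alpha}Z(\zeta)$, the left side of \eqref{zeq} equals $r^{i\alpha-2}$ times
\[
(1-\zeta^2)Z_{\zeta\zeta}+(d-3+2i\alpha)\zeta Z_\zeta-i\alpha(d-2+i\alpha)Z ,
\]
and $z_\tau^2-z_r^2=r^{2i\alpha-2}(Z_\zeta^2-(i\alpha Z-\zeta Z_\zeta)^2)$. We multiply by $-i\sigma h^2$ and use $\zeta^2=-i\sigma\xi^2$. Then \eqref{aux} and its conjugate become $hZ'=iP$, $hW'=iR$ and
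\begin{equation}\label{sys}
\begin{split}
ih\Lambda P'&=d_0Z-2d_1\xi P-\frac{2\theta EW}{1+EZW}\Big(P^2+\frac{i\sigma}4(Z-2\xi P)^2\Big)+\mu S,\\
ih\Lambda R'&=-\bar d_0W-2\bar d_1\xi R-\frac{2\theta EZ}{1+EZW}\Big(R^2+\frac{i\sigma}4(W+2\xi R)^2\Big)+\bar\mu S_*.
\end{split}
\end{equation}
Here $\Lambda=1+i\sigma\xi^2$, $d_0=1-\frac2d+\frac{i\sigma}4$, $d_1=1-\frac3d+\frac{i\sigma}2$, and
\[
S=\sqrt h\,e^{i\Phi_+(2)/h}(\xi/2)^{i\alpha}\chi(\xi^2),\qquad|S_*|=\sqrt h\,|\chi(-\xi^2)| .
\]
For real $x$ we have $|\chi(x)|=\frac{|x|}{1+x^2}\exp\big(-\frac{c_0}h\frac{(x-4)^2}{1+(x-4)^2}\big)$. It follows that
\begin{equation}\label{S}
|S|\leq\sqrt h,\qquad\int_0^\infty|S|\,d\xi\leq Ch,\qquad|S_*|\leq\frac{Ce^{-c/h}}{1+\xi^2}.
\end{equation}
The last bound also holds for $S$ outside any fixed neighborhood of $\xi=2$.

With the weight $m(\xi)=\max\{1,(|\xi-1|+h^{2/3})^{-1/4}\}\leq h^{-1/6}$, define
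\begin{equation}\label{norm}
\|f\|_\alpha=\sup_{\xi\geq0}\Big\{\frac{|\bZ|+\xi|Z-2\xi P|}m+|\bW|+\xi|W+2\xi R|\Big\}.
\end{equation}
Near the center we use the functions
\begin{equation}\label{u}
u_1=\xi^{-i\alpha}Z=(1-\eta)^{-i\alpha}f,\qquad u_2=\xi^{i\alpha}W=(1-\eta)^{i\alpha}f^* .
\end{equation}
One has $\xi|Z-2\xi P|=2h|\xi_0||1-\eta|^2|\partial_\eta u_1|$, and similarly for $W$. By the maximum principle, for fixed $d$ the norm \eqref{norm} is equivalent to that of $\cA^1$. It is jointly continuous in $(f,\alpha)$.

\subsection{Useful lemmas}

\begin{lemma}\label{lin}
Let $d\geq3$ and $\alpha>0$. For each $G\in\cA^0$ there is exactly one $f\in\cA^2$ with $L_\alpha f=G$, and it satisfies $i\alpha f(0)+f'(0)=0$. The operator $L_\alpha^{-1}:\cA^0\to\cA^2$ is bounded and is norm continuous in $\alpha$.
\end{lemma}

\begin{proof}
The only singular points in $\overline\Omega$ are $\eta=\frac12$, with exponents $0$ and $\frac{d-1}2+i\alpha\notin\mathbb Z$, and $\eta=0$, with exponents $0$ and $2-d$. By the Frobenius method, $L_\alpha f=G$ has a solution holomorphic at $\frac12$ with any prescribed value there. It extends to $\Omega$ and is $C^2$ on $\overline\Omega\setminus\{0\}$. Let $f_1\neq0$ be such a solution for $G=0$.

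The homogeneous solution regular at $0$ is $f_0={}_2F_1(-i\alpha,\frac{d-1}2;d-1;2\eta)$. Its series does not terminate, so its radius of convergence is $\frac12$, and $f_0$ is singular at $\frac12$. Hence $f_0$ and $f_1$ are independent, and $f_1$ is unbounded at $0$. This proves uniqueness.

Let $V=i\alpha f+(1-\eta)f'$. Near $0$ the equation reads $V'+\frac{d-1}\eta V=H$, where $H$ is a linear combination of $f,V,G$ with holomorphic coefficients. The system
\[
V(\eta)=\eta\int_0^1t^{d-1}H(t\eta)\,dt,\qquad f(\eta)=\int_0^\eta\frac{V(t)-i\alpha f(t)}{1-t}\,dt
\]
is solved by contraction near the corner $0$ of $\overline\Omega$. Its solution is $C^2$ up to $0$, because $V/\eta$ is continuous. Any solution holomorphic in $\Omega$ differs from this one by $c_1f_0+c_2f_1$, and subtracting $c_2f_1$ gives existence. Every solution in $\cA^2$ has $V(0)=0$, since $V/\eta$ is bounded.

Finally, let $\tilde L_\alpha$ be $L_\alpha$ with $V/\eta$ replaced by $(V-V(0))/\eta$. The map $f\mapsto(\tilde L_\alpha f,V(0))$ is a bounded bijection from $\cA^2$ to $\cA^0\times\C$ which is continuous in $\alpha$. The same then holds for its inverse.
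\end{proof}

The next lemma is the classical Airy approximation at a simple turning point.

\begin{lemma}[\cite{Olver}, Chapter 11, \S3]\label{airy}
Let $q=\xi^2-1$. Put $D(\xi)=\int_\xi^1\sqrt{-q}$ for $\xi\leq1$, and $D(\xi)=0$ for $\xi\geq1$. On $[\frac12,\frac32]$, the system $h\psi_1'=\psi_2$, $h\psi_2'=-q\psi_1$ has solutions $\psi^\pm$ with $|\psi^\pm|\leq Cme^{\pm D/h}$ such that, at each fixed $\xi>1$ and as $h\to0$,
\begin{align*}
\psi^-&=(q^{-1/4}\cos\vartheta,\,-q^{1/4}\sin\vartheta)+o(1),\\
\psi^+&=(q^{-1/4}\sin\vartheta,\,q^{1/4}\cos\vartheta)+o(1),\qquad\vartheta=\frac1h\int_1^\xi\sqrt q-\frac\pi4 .
\end{align*}
In particular, their Wronskian tends to $1$.
\end{lemma}

On bounded intervals, the linear part of \eqref{sys} is $hY'=(i\sA+h\sB+O(h^2))Y$. Here $\sA=\diag(\sA_1,\sA_2)$, $\sB=\diag(\sB_1,\sB_2)$, and
\[
\sA_j=\begin{pmatrix}0&1\\-\varepsilon_j&2\xi\end{pmatrix},\qquad
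\sB_j=\begin{pmatrix}0&0\\\frac12-2\varepsilon_j\xi^2&4\xi^3-2\varepsilon_j\xi\end{pmatrix}.
\]
The eigenvalues of $\sA_1$ are $\lambda_\pm$, and those of $\sA_2$ are $\nu_\pm$. We define the \emph{amplitudes} $a_\pm$ (for $\xi>1$) and $b_\pm$ (for $\xi\geq0$) of $Y$ by
\begin{equation}\label{amp}
\bZ=\sum_\pm a_\pm w_\pm e^{i\Phi_\pm/h}(1,\lambda_\pm),\qquad\bW=\sum_\pm b_\pm\hat w_\pm e^{i\Psi_\pm/h}(1,\nu_\pm),
\end{equation}
where the positive functions $w_\pm,\hat w_\pm$ solve the transport equations
\begin{equation}\label{transport}
\frac{w_\pm'}{w_\pm}=\frac{(1-2\xi\lambda_\pm)^2-2\lambda_\pm'}{4(\lambda_\pm-\xi)},\qquad
\frac{\hat w_\pm'}{\hat w_\pm}=\frac{(1+2\xi\nu_\pm)^2-2\nu_\pm'}{4(\nu_\pm-\xi)} .
\end{equation}
With this choice the diagonal terms cancel: $hY'=(i\sA+h\sB)Y$ is equivalent to
\begin{equation}\label{off}
a_\pm'=n_\pm e^{\mp i(\Phi_+-\Phi_-)/h}a_\mp,\qquad b_\pm'=\hat n_\pm e^{\mp i(\Psi_+-\Psi_-)/h}b_\mp,
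\end{equation}
with smooth functions $n_\pm(\xi),\hat n_\pm(\xi)$ independent of $h$. For the lower sign, the right sides of \eqref{transport} are $O(\xi^{-3})$ at infinity. Near $1$, we have $w_\pm'/w_\pm=-\frac\xi{2q}+O(q^{-1/2})$. We can therefore normalize by $w_-(\infty)=\hat w_-(\infty)=\hat w_+(0)=1$ and
\begin{equation}\label{w0}
q^{1/4}w_\pm=w_0+O(\sqrt{\xi-1})\qquad(\xi\to1),
\end{equation}
with the same $w_0>0$ for both signs.

For odd $k$, let $\mathcal P_k$ be the space of homogeneous polynomial vector fields of degree $k$ on $\C^4$ that commute with $(\bZ,\bW)\mapsto(t\bZ,t^{-1}\bW)$ for all $t\neq0$. Thus the $\bZ$-component contains one more factor from $\bZ$ than from $\bW$, and conversely. Let $\mathcal H(\xi)G=D_YG\cdot\sA Y-\sA G$.

\begin{lemma}\label{res}
The operator $\mathcal H(\xi)$ is invertible on $\mathcal P_3$ and $\mathcal P_5$ for $\xi$ near $1$, and for all but finitely many $\xi$ in any bounded part of $[1,\infty)$. On $\mathcal P_3$, the only eigenvalue with a zero in $(1,\infty)$ is
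\[
2\lambda_-+\nu_--\lambda_+=\varphi',\qquad\varphi:=2\Phi_-+\Psi_--\Phi_+ ,
\]
and it belongs to a single monomial. Its only zero is $\xi_*=5/\sqrt{24}$. Moreover $\varphi''(\xi_*)\neq0$ and $\varphi_*:=\varphi(\xi_*)<0$.
\end{lemma}

\begin{proof}
An eigenvalue of $\mathcal H$ on $\mathcal P_k$ is a sum of $k$ eigenvalues of $\sA$, minus one eigenvalue of $\sA$. It has the form
\[
(k-1)\xi+j_1\sqrt{\xi^2-1}+j_2\sqrt{\xi^2+1},\qquad j_1,j_2\in\mathbb Z .
\]
This is nonzero at $\xi=1$, because $\sqrt2$ is irrational, and it is analytic for $\xi>1$. The first claim follows.

For $k=3$, one of $j_1,j_2$ is $\pm1$ and the other is $\pm1$ or $\pm3$. By concavity of the square root,
\[
\lambda_-+\nu_-=2\xi-\sqrt{\xi^2-1}-\sqrt{\xi^2+1}>0 .
\]
So the eigenvalue is positive if $j_1,j_2\geq-1$. It is also positive if $(j_1,j_2)=(-3,1)$, and it is negative if $j_2=-3$. There remains $\varphi'=2\xi-3\sqrt{\xi^2-1}-\sqrt{\xi^2+1}$. This function has negative derivative, and $\sqrt{24}\,\varphi'(\xi_*)=10-3-7=0$. Lastly,
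\[
\varphi(\xi)=-\int_\xi^\infty(\lambda_-+\nu_-)-2\int_1^\xi\sqrt q<0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{osc}
Fix $0<\delta<\frac1{100}$ and $X\geq3$. For $1+\delta\leq\xi\leq X$, let
\[
I_\pm(\xi)=\pm\frac ih\int_\xi^X\frac{S\,e^{-i\Phi_\pm/h}}{(\lambda_+-\lambda_-)w_\pm},\qquad
I_*(\xi)=-\frac{2i}{\sqrt h}\int_\xi^X\frac{\lambda_-^2w_-^2\hat w_-}{(\lambda_+-\lambda_-)w_+}\,e^{i\varphi/h}.
\]
As $h\to0$ we have, uniformly in $\xi$, $I_-=o(1)$ and $|I_+|+|I_*|\leq C+o(1)$, with $C$ independent of $\delta$ and $X$. The increments of $I_*$ are $o(1)$ on closed intervals not containing $\xi_*$. There are absolute constants $k_1,k_2\in\C\setminus\{0\}$ such that
\[
I_+(1+\delta)=k_1+o(1),\qquad I_*(1+\delta)=k_2e^{i\varphi_*/h}+o(1).
\]
\end{lemma}

\begin{proof}
Since $\xi_*>1.02$, the claims on $I_*$ follow from Lemma \ref{res}. We use van der Corput's lemma and stationary phase on a fixed neighborhood of $\xi_*$, and integration by parts elsewhere.

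The integrand of $I_\pm$, including the factor in front, is $h^{-1/2}e^{\Theta_\pm/h}$ times a smooth nonvanishing function independent of $h$, where
\[
\Theta_\pm=i\Phi_+(2)-i\Phi_\pm+\frac i2\log\frac\xi2-c_0\frac{\xi^2-4}{\xi^2-4+i}.
\]
The real part of $\Theta_\pm$ is negative except at $\xi=2$, where it has a nondegenerate maximum. Since $\frac14+4c_0=\lambda_+(2)$, we have $\Theta_+(2)=\Theta_+'(2)=0$ and $\Theta_-'(2)\neq0$. Integration by parts near $2$ gives $I_-=O(\sqrt h)$. For $I_+$ we substitute $\xi=2+\sqrt h\,t$. This gives the bound, and by dominated convergence $I_+(1+\delta)$ tends to a nonzero multiple of $\int_\R e^{\Theta_+''(2)t^2/2}dt\neq0$.
\end{proof}

\subsection{Some propositions}
Fix positive numbers $A_0,K_1,C_0$. We call a solution $(f,\mu)\in\cA^2\times\C$ of \eqref{aux} \emph{admissible} if
\begin{gather*}
|\alpha-\tfrac12\sqrt d|\leq A_0,\qquad0\leq K\leq K_1,\qquad\theta(1-\kappa)=0,\\
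\|f\|_\alpha\leq C_0,\qquad|\mu|\leq C_0 .
\end{gather*}
In this subsection $d$ is large in terms of $A_0,K_1,C_0$. The symbol $o(1)$ denotes a quantity that tends to zero as $d\to\infty$, uniformly over admissible solutions. We follow such a solution along the boundary, from the center $\xi=\infty$ down to $\xi=0$.

\begin{proposition}\label{center}
There is $X=X(K_1)\geq3$ such that, for every admissible solution, the expression in braces in \eqref{norm} is bounded on $[X,\infty)$ by an absolute constant, and
\[
a_-(X),\ b_-(X)=\kappa+o(1),\qquad a_+(X),\ b_+(X)=o(1).
\]
\end{proposition}

\begin{proof}
We use only \eqref{sys}, the bound on $\mu$, and the fact that the functions \eqref{u} are $C^2$ up to $\eta=0$, with $u_j=\kappa$ and $\partial_\eta u_j=0$ there (Lemma \ref{lin}). We may assume $\kappa=1$. Otherwise $\theta=0$, the system is linear, and we add $1-\kappa$ times the homogeneous solution given by $f_0$ and $f_0^*$, to which the argument below also applies.

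\smallskip
\emph{Step 1: Riccati equations.} Let $\rho=\xi^{-2}\in[0,\rho_0]$. In this proof a prime denotes $d/d\rho$. Put
\[
\gamma_j=-ihu_j'/u_j,\qquad\omega=Eu_1u_2,\qquad M=\rho(\rho+i\sigma).
\]
Then
\begin{equation}\label{PR}
P=\frac Z{2\xi}(1-4\rho\gamma_1),\qquad R=-\frac W{2\xi}(1+4\rho\gamma_2),\qquad h\omega'=i(\gamma_1+\gamma_2)\omega .
\end{equation}
As long as $\frac12\leq|u_j|\leq2$, substitution in \eqref{sys}, together with $\sigma h=2/d$ and \eqref{S}, gives
\begin{equation}\label{ric}
ihM\gamma_j'=\mathcal F_j(\gamma_j)+O(e^{-c/h}),
\end{equation}
where
\[
\mathcal F_j(\gamma)=\Big(1-\frac{3ih\rho}2\Big)\gamma+\frac{ih\varepsilon_j}8+\Big(1-\frac{2\theta\omega}{1+\omega}\Big)\Big(\frac1{16}-\frac{\varepsilon_j\rho\gamma}2+M\gamma^2\Big).
\]
Each $u_j$ is a $C^2$ function of $\sqrt\rho$ with vanishing derivative at $0$. Hence $\gamma_j$ is continuous at $\rho=0$, and $\rho\gamma_j'\to0$ there.

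\smallskip
\emph{Step 2: an approximate solution.} We treat $\beta$ and $\theta$ as bounded parameters. We seek
\[
\Gamma_j(\rho,\omega)=\sum_{k+2l\leq5}\gamma_j^{kl}(\rho)\,\omega^kh^l
\]
such that
\[
ihM\partial_\rho\Gamma_j-M(\Gamma_1+\Gamma_2)\,\omega\partial_\omega\Gamma_j-\mathcal F_j(\Gamma_j)=O\big((|\omega|^2+h)^3\big).
\]
At order zero, $\gamma_j^{00}=-\frac1{16}+O(\rho)$ is the smooth real root of $16\gamma+(\varepsilon_j-4\rho\gamma)^2=0$. Put
\[
\ell_j=1-\tfrac12\varepsilon_j\rho+2\rho^2\gamma_j^{00}=\sqrt{1-\varepsilon_j\rho},\qquad\Upsilon=\gamma_1^{00}+\gamma_2^{00}=-\tfrac18+O(\rho).
\]
The terms of order $\omega^kh^l$ express $(\ell_j+k\rho^2\Upsilon)\gamma_j^{kl}$ through earlier coefficients. So all the coefficients exist and are smooth on a fixed interval $[0,\rho_1]$, with $\rho_1\leq\frac19$. We shall take $\rho_0\leq\rho_1$. The constants below depend on $K_1$ but not on $\rho_0$.

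\smallskip
\emph{Step 3: the error.} Let $e_j=\gamma_j-\Gamma_j(\rho,\omega(\rho))$ and $e=(e_1,e_2)$. At $\rho=0$, equation \eqref{ric} gives $e(0)=O(h^3)$. We work on the largest initial subinterval of $[0,\rho_0]$ on which $\frac12\leq|u_j|\leq2$ and $|e|\leq h$. There $\omega=O(\sqrt h)$ and
\[
ihMe_j'=\mathcal F_j(\Gamma_j+e_j)-\mathcal F_j(\Gamma_j)+M(e_1+e_2)\,\omega\partial_\omega\Gamma_j+O(h^3).
\]
The difference of the first two terms is $(\ell_j+\rho\, t_j(\rho)\omega+O(h\rho))e_j$, with $t_j$ smooth. With $\mathcal W=\rho^{-1}(\rho+h)^{-2}$, we obtain
\begin{equation}\label{err}
e'=\mathcal De+\frac\omega h\mathcal Be+O\Big(\frac{|e|}{\rho+h}\Big)+O(h^2\mathcal W),\qquad\mathcal D=\frac{\diag(\ell_1,\ell_2)}{ihM},
\end{equation}
where $|\mathcal B|\leq C(\rho+h)^{-1}$ and $|\mathcal B'|\leq C(\rho+h)^{-2}$. The diagonal entries of $\mathcal D$ provide damping:
\[
\operatorname{Re}\mathcal D_j=-\frac{2\beta\ell_j}{\rho(\rho^2+\sigma^2)}\leq-c\mathcal W .
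\]
For $\rho\leq h^{1/3}$, the other coefficients of $e$ in \eqref{err} are $O(h^{1/6}\mathcal W)$. So $|e|$ decreases wherever it exceeds $Ch^2$, and $|e|\leq Ch^2$ in this range.

For $\rho\geq h^{1/3}$ we first remove the oscillating coefficient. Set
\[
e=(I+\omega\mathcal G)\tilde e,\qquad\mathcal G_{jk}=\frac{\mathcal B_{jk}}{i\Upsilon-h(\mathcal D_j-\mathcal D_k)} .
\]
Since $h|\mathcal D_1-\mathcal D_2|$ is comparable to $\rho^{-1}$, the denominators stay away from zero if $\rho_1$ is small. Thus $\mathcal G=O(\rho^{-1})$, $\mathcal G'=O(\rho^{-2})$ and $\omega\mathcal G=O(h^{1/6})$. Using $h\omega'=i\Upsilon\omega+O(h)$ and $\omega^2=O(h)$, we find
\[
\tilde e'=\mathcal D\tilde e+O(\rho^{-2}|\tilde e|)+O(h^2\mathcal W).
\]
Here $\mathcal W$ is comparable to $\rho^{-3}$. If $\rho_0=\rho_0(K_1)$ is small, the damping dominates again, and $|e|\leq Ch^2$ throughout.

\smallskip
\emph{Step 4: conclusion.} We now have
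\[
\gamma_j=\gamma_j^{00}+h\gamma_j^{01}+\gamma_j^{10}\omega+\gamma_j^{20}\omega^2+O(h^{3/2}).
\]
By \eqref{PR},
\[
\frac{\omega^2}h=\frac{(\omega^2)'}{2i\Upsilon}+O(\sqrt h),\qquad\frac\omega h=\frac{\omega'}{i\Upsilon}-\frac{\gamma_1^{10}+\gamma_2^{10}}\Upsilon\,\frac{\omega^2}h+O(\sqrt h).
\]
Integrating by parts, we see that the terms containing $\omega$ contribute $O(\sqrt h)$ to $\log u_j=\frac ih\int_0^\rho\gamma_j$. Hence
\[
u_j=(1+O(\sqrt h))\exp\Big(\frac ih\int_0^\rho\gamma_j^{00}+i\int_0^\rho\gamma_j^{01}\Big).
\]
As $\gamma_j^{00}$ is real, $\frac23\leq|u_j|\leq\frac32$ for small $\rho_0$. So the subinterval of Step 3 is all of $[0,\rho_0]$. Take $X=\rho_0^{-1/2}$. The bound on $[X,\infty)$ follows from \eqref{PR}.

The expression $\gamma_j^{00}+h\gamma_j^{01}$ is the two-term WKB expansion for the linear equation. Written for $P/Z$ and $R/W$ by means of \eqref{PR}, the same expansions are $\lambda_--ihw_-'/w_-$ and $\nu_--ih\hat w_-'/\hat w_-$, up to $O(h^2)$. Our normalizations at infinity then give, at $\xi=X$,
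\[
\bZ=w_-e^{i\Phi_-/h}(1,\lambda_-)+o(1),\qquad\bW=\hat w_-e^{i\Psi_-/h}(1,\nu_-)+o(1).\qedhere
\]
\end{proof}

\begin{proposition}\label{main}
There is $C_1=C_1(K_1)$, independent of $C_0$, such that for large $d$ every admissible solution satisfies $\|f\|_\alpha\leq C_1$, $|\mu|\leq C_1$ and
\begin{equation}\label{key}
k_1\mu+\theta Kk_2e^{2i\alpha\varphi_*}+i\kappa=o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $X$ be as in Proposition \ref{center}, and let $\delta>0$ be small. Constants in $O(\cdot)$ may depend on $C_0$ and $K_1$.

\smallskip
\emph{Step 1: normal form.} We have $|\bZ|\leq C_0m$ and $|\bW|\leq C_0$. So an element of $\mathcal P_k$, evaluated at $Y$, is $O(m^{(k+1)/2})$. Also $Em=O(h^{1/3})$. On $[0,X]$, system \eqref{sys} takes the form
\[
hY'=(i\sA+h\sB)Y+iEN_3+iE^2N_5-i\mu S\mathbf e+O(h^{3/2}m^4),
\]
where $\mathbf e=(0,1,0,0)$, $N_3=2\theta(0,WP^2,0,ZR^2)$ and $N_5=-ZWN_3$. On a closed interval where $\mathcal H$ is invertible on $\mathcal P_3$ and $\mathcal P_5$, define $G_3(\xi)\in\mathcal P_3$ and $G_5(\xi)\in\mathcal P_5$ by
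\[
\mathcal HG_3=-N_3,\qquad\mathcal HG_5=-N_5-D_YG_3\cdot N_3 .
\]
Then $\tilde Y=Y+EG_3+E^2G_5$ satisfies $\tilde Y-Y=O(h^{1/6})$ and
\begin{equation}\label{nf}
h\tilde Y'=(i\sA+h\sB)\tilde Y-i\mu S\mathbf e+O(h^{3/2}m^4+\sqrt h\,|S|).
\end{equation}
The remainder in \eqref{nf}, divided by $h$, has integral $O(\sqrt h\log\frac1h)=o(1)$. We write $\tilde a_\pm,\tilde b_\pm$ for the amplitudes of $\tilde Y$.

\smallskip
\emph{Step 2: passage through the resonance.} We claim that, uniformly on $[1+\delta,X]$,
\begin{equation}\label{pass}
a_-,\ b_-=\kappa+o(1),\qquad b_+=o(1),\qquad a_+=\mu I_++\theta KI_*+o(1).
\end{equation}
At $\xi=X$ this is Proposition \ref{center}. Let $\Sigma$ be the finite set of exceptional points of Lemma \ref{res} in $[1,X]$. Surround each of them by an interval of small length $\delta_1$.

Outside these intervals we use \eqref{nf}. The amplitudes of $\tilde Y$ have bounded total variation, by \eqref{S}. So the terms \eqref{off} contribute $O(h)$ after an integration by parts. The source contributes $\mu I_\pm'$ to $\tilde a_\pm'$. By Lemma \ref{osc}, the increments of $a_-$, $b_\pm$ and $a_+-\mu I_+-\theta KI_*$ are $o(1)$.

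Inside these intervals we use $\tilde Y=Y+EG_3^\circ$ instead. Here $G_3^\circ$ removes all the monomials of $N_3$, in the eigenbasis of $\sA$, except the one singled out in Lemma \ref{res}. It is smooth on all of $[1+\delta,X]$. We get
\begin{gather*}
\tilde a_-'=\mu I_-'+O(1),\qquad\tilde b_\pm'=O(1),\\
\tilde a_+'=\mu I_+'+\theta K\,\tilde a_-^2\tilde b_-\,I_*'+O(1),
\end{gather*}
with constants independent of $\delta_1$. Hence $a_-$ and $b_\pm$ change by $O(\delta_1)+o(1)$. In particular $\theta\tilde a_-^2\tilde b_-=\theta+O(\delta_1)+o(1)$, because $\theta\kappa^3=\theta$.

Now integrate the term containing $I_*'$ by parts. Near $\xi_*$, the function $I_*$ is bounded and $S$ is negligible, so $(\tilde a_-^2\tilde b_-)'=O(1)$. Near the other points of $\Sigma$, the increments of $I_*$ are $o(1)$ and $\tilde a_-^2\tilde b_-$ has bounded variation. In both cases $a_+-\mu I_+-\theta KI_*$ changes by $O(\delta_1)+o(1)$. Since $\delta_1$ is arbitrary, \eqref{pass} follows.

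\smallskip
\emph{Step 3: the turning point.} By Lemma \ref{res}, \eqref{nf} holds on a fixed neighborhood of $1$, and $S$ is negligible there. Let $\Phi_0=\Phi_-(1)+\frac12(\xi^2-1)$, so that $\Phi_\pm=\Phi_0\pm\int_1^\xi\sqrt q$. Put
\[
\psi=e^{-i\Phi_0/h}\big(\tilde Z,\ i(\tilde P-\xi\tilde Z)\big).
\]
Since $\sqrt h\,m^3\leq1$, we obtain
\[
h\psi_1'=\psi_2+O(hm),\qquad h\psi_2'=-q\psi_1+O(hm).
\]
Write $\psi=c_-\psi^-+c_+\psi^+$, with $\psi^\pm$ from Lemma \ref{airy}. Variation of constants gives
\[
|c_\pm|+|c_\pm'|\leq C'm^2e^{\mp D/h}.
\]
Here and below $C'$ depends on $C_0$ and $K_1$, but not on $\delta$. We integrate $c_+'$ from $1-\delta$ and $c_-'$ from $1+\delta$. Since $D$ is nonincreasing and $\int_{1-\delta}^{1+\delta}m^2\leq4\sqrt\delta$, we get on $[1-\frac\delta2,1+\delta]$
\begin{equation}\label{cpm}
|c_+|e^{D/h}\leq C'\sqrt\delta+o(1),\qquad|c_-|e^{-D/h}\leq|c_-(1+\delta)|+C'\sqrt\delta .
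\end{equation}
At $\xi=1+\delta$, comparison of \eqref{amp} with Lemma \ref{airy} yields
\begin{align*}
c_-&=q^{1/4}\big(e^{i\pi/4}w_+a_++e^{-i\pi/4}w_-a_-\big)+o(1),\\
c_+&=iq^{1/4}\big(e^{i\pi/4}w_+a_+-e^{-i\pi/4}w_-a_-\big)+o(1).
\end{align*}
By \eqref{w0}, \eqref{pass} and \eqref{cpm}, $|a_++ia_-|\leq C'\sqrt\delta+o(1)$ at this point. By \eqref{pass} and Lemma \ref{osc}, $a_++ia_-$ differs there by $o(1)$ from the left side of \eqref{key}, which does not depend on $\delta$. Letting first $d\to\infty$ and then $\delta\to0$ proves \eqref{key}.

It follows that $|\mu|\leq C(1+K_1)$. Now fix $\delta$ so small that $C'\sqrt\delta\leq1$. Then \eqref{w0}, \eqref{pass} and \eqref{cpm} give $|\bZ|\leq C(K_1)m$ on $[1-\frac\delta2,X]$. The amplitudes $b_\pm$ are regular across $\xi=1$. As in Step 2, \eqref{nf} shows that they change by $o(1)$ on $[1-\frac\delta2,1+\delta]$.

\smallskip
\emph{Step 4: the interval $[0,1-\frac\delta2]$.} The two arcs of $\partial\Omega$ meet at $\xi=0$. Since $|\xi_0^{i\alpha}|=e^{-\pi\alpha/4}$, the definitions of $Z$ and $W$ give
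\[
|\bZ(0)|=e^{-\pi\alpha/2}|\bW(0)|\leq C_0e^{-\pi\alpha/2}.
\]
On $[0,1-\frac\delta4]$, system \eqref{sys} implies $h\bZ'=i\sA_1\bZ+O(\sqrt h\,|\bZ|)+O(e^{-c/h})$. The eigenvalues $i\xi\pm\sqrt{1-\xi^2}$ of $i\sA_1$ stay away from the imaginary axis. Diagonalize $\sA_1$, and apply Duhamel's formula from $0$ to the decaying component and from $1-\frac\delta4$ to the growing one. For small $c'>0$, the quantity
\[
\mathcal M=\sup_{0\leq\xi\leq1-\delta/4}e^{c'(1-\delta/4-\xi)/h}|\bZ(\xi)|
\]
then satisfies $\mathcal M\leq O(1)+O(\sqrt h)\mathcal M$. So $\bZ$ is exponentially small on $[0,1-\frac\delta2]$. On this interval $h\bW'=(i\sA_2+h\sB_2)\bW+O(h^2)$, and $b_\pm$ again change by $o(1)$.

We have shown that $|\bZ|\leq C(K_1)m$ and $|\bW|\leq C(K_1)$ on $[0,X]$. Together with Proposition \ref{center}, this bounds $\|f\|_\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm1}, Theorem \ref{thm2} and Theorem \ref{thm3}}\label{sec3}

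\subsection{Proof of Theorem \ref{thm2}}
We use the Leray--Schauder degree and its homotopy invariance, see \cite[\S8]{Deimling}. By \eqref{key}, when $\theta=\kappa=1$ the number $-k_1\mu$ is close to
\[
H_0(K,\alpha)=i+Kk_2e^{2i\alpha\varphi_*}.
\]
Let $K_*=1/|k_2|$, $K_1=2K_*$, $A_0=\pi/|\varphi_*|$ and $C_0=C_1(K_1)+1$. Since $\varphi_*\neq0$, there is $\alpha_*$ with $|\alpha_*-\frac12\sqrt d|\leq\frac12A_0$ and $H_0(K_*,\alpha_*)=0$. Thus
\[
H_0=i\Big(1-\frac K{K_*}e^{2i\varphi_*(\alpha-\alpha_*)}\Big).
\]
On the rectangle
\[
\mathcal R=\{\tfrac12K_*<K<2K_*,\ |\alpha-\alpha_*|<\tfrac14A_0\},
\]
the map $H_0$ has the single zero $(K_*,\alpha_*)$. This zero is nondegenerate, and $|H_0|\geq\frac12$ on $\partial\mathcal R$.

Fix a large $d$. In the real Banach space $\cA^1\times\C\times\R^2$, consider the bounded open set
\[
\mathcal O=\{(f,\mu,K,\alpha):\ \|f\|_\alpha<C_0,\ |\mu|<C_0,\ (K,\alpha)\in\mathcal R\}.
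\]
On $\overline{\mathcal O}$, the maximum principle gives
\[
|Eff^*|\leq E\sup|ZW|\leq K_1C_0^2h^{1/3}\leq\tfrac12\quad\text{in }\Omega .
\]
So $N(f)\in\cA^0$ is bounded and continuous on $\overline{\mathcal O}$. Identifying $\C$ with $\R^2$ in the last component, define
\[
\mathcal T_\theta=\Big(f-L_\alpha^{-1}\big(\theta N(f)+\mu g\big),\ \ f(0)-1,\ \ -k_1\mu+(1-\theta)Kk_2e^{2i\alpha\varphi_*}\Big).
\]
By Lemma \ref{lin} and the compactness of $\cA^2\subset\cA^1$, this is a homotopy of compact perturbations of the identity.

Suppose that the first two components vanish at a point of $\overline{\mathcal O}$. Then $(f,\mu)$ is admissible with $\kappa=1$. By Proposition \ref{main}, we have $\|f\|_\alpha<C_0$ and $|\mu|<C_0$, and the third component equals $H_0+o(1)$. Hence $\mathcal T_\theta$ has no zero on $\partial\mathcal O$.

We deform $\mathcal T_0$ three more times, again without zeros on $\partial\mathcal O$.
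\begin{enumerate}
\item Move the third component linearly to $H_0$. This is allowed by the same argument. From now on every zero has $(K,\alpha)=(K_*,\alpha_*)$.
\item Move $\alpha$ to $\alpha_*$ in the first component. This does not change the zeros.
\item Replace $f(0)-1$ by $f(0)-\kappa$, and decrease $\kappa$ to $0$. This is allowed by Proposition \ref{main} with $\theta=0$.
\end{enumerate}
The resulting map is the product of $H_0$ and a linear compact perturbation of the identity on $\cA^1\times\C$. The linear factor has no zero on the boundary of a ball, so it is invertible. The degree is therefore $\pm1$, and $\mathcal T_1$ has a zero in $\mathcal O$. At this zero $\mu=0$, and we have found $f\in\cA^2$ with
\[
L_\alpha f=N(f),\qquad f(0)=1,\qquad\|f\|_\alpha\leq C_1 .
\]

On $[0,1]$ we have $f^*=\bar f$, so \eqref{ansatz} solves \eqref{zeq}. The function $f$ is analytic on $(0,1)$, and in particular across the light cone. It is smooth up to $\eta=1$, which is a regular point of the equation. Near the center, write $z=\sqrt E\,\tau^{i\alpha}u(r/\tau)$, where
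\[
u(\varrho)=(1+\varrho)^{i\alpha}f\Big(\frac\varrho{1+\varrho}\Big).
\]
Then $u\in C^2$, and $u'(0)=0$ by Lemma \ref{lin}. So $u(|\by|)$ is $C^2$ in the unit ball of $\R^d$. It solves there a semilinear system with smooth nonlinearity and elliptic principal part $\sum_{a,b}(\delta_{ab}-y_ay_b)\partial_a\partial_b$. By Schauder estimates it is smooth.

Finally, $u$ is bounded and holomorphic in $|\arg\varrho|<\frac\pi4$. Its modulus is $|Z|$ on one boundary ray and $|W|$ on the other. By the Phragm\'en--Lindel\"of principle, $|u|\leq C_1h^{-1/6}$ in the sector. Cauchy's estimate gives $\varrho|u'(\varrho)|\leq Ch^{-1/6}$ for $\varrho>0$. Since $\sqrt E\leq Ch^{1/4}$, we conclude that $|z|+r|z_r|\leq Ch^{1/12}\leq Cd^{-1/24}$. This proves Theorem \ref{thm2}.\qed

\subsection{Proof of Theorem \ref{thm1}}
Let $n$ be a large multiple of $4$. Let $z(\tau,r)$ be given by Theorem \ref{thm2} with $d=n+2$. We first localize $z$. Choose $\chi_1\in C_c^\infty((\frac18,\frac34))$ with $\chi_1=1$ on $[\frac14,\frac12]$. The local theory of semilinear wave equations on $\R^{1+d}$ gives $T\in(0,\frac1{16})$ and a smooth radial solution $\tilde z$ of \eqref{zeq} for $0\leq\tau\leq T$, with
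\[
(\tilde z,\tilde z_\tau)|_{\tau=0}=\chi_1(r)\,(z,z_\tau)|_{\tau=0}.
\]
By finite speed of propagation, $\tilde z=z$ for $\frac5{16}\leq r\leq\frac7{16}$, and $\tilde z=0$ for $r\geq1$. After decreasing $T$, we also have $|\tilde z|+r|\tilde z_r|\leq Cd^{-1/24}$.

Use $z$ for $r\leq\frac38$ and $\tilde z$ for $r\geq\frac38$, and put $t=T-\tau$. This defines a wave map $\phi$ to which Lemma \ref{red} applies for $t<T$. The solution \eqref{twist} has the stated smoothness and support.

\emph{Proof of (i) and (iii).} By \eqref{F} and \eqref{stereo},
\[
|\bF-I|\leq|\phi-(1,0,0)|+r|\phi_r|\leq Cn^{-1/24}.
\]
Property (iii) follows from \eqref{ansatz} with $\lambda=e^{-2\pi/\alpha}$. Hence, near $(T,0)$, the pair $(\bF,\bv)$ is invariant under $(\tau,\by)\mapsto(\lambda\tau,\lambda\by)$. As it is smooth away from that point,
\begin{equation}\label{symb}
|\nabla_y^k(\bF,\bv)|\leq C_{n,k}(\tau+|\by|)^{-k},\qquad k\geq0 .
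\end{equation}
In particular $\bv$ is bounded.

\emph{Proof of (ii).} At the origin, $\nabla\bar\bv=Q(\phi_t)Q(\phi)^{\mathrm T}$. This matrix is skew-symmetric because $Q(\phi)$ is orthogonal. Its norm is
\[
|\phi_t(t,0)|=\frac{2|z_\tau|}{1+|z|^2}\Big|_{r=0}=\frac{2\alpha\sqrt E}{1+E}\,\frac1{T-t}.
\]

\emph{Proof of (iv).} Let $0\leq s<\frac n2$. Split $(\bF-I,\bv)$ smoothly into pieces supported where $\tau+|\by|$ is comparable to $2^{-j}$. By \eqref{symb} and scaling, the $j$-th piece has $H^s$ norm $O(2^{j(s-n/2)})$, which is summable. Since $\bU$ is bounded and has fixed compact support, the first claim follows.

Suppose that the second claim fails. Then $(\bF-I,\bv)$ is bounded in $H^{n/2}$ along a sequence $t\to T$, so $\nabla^{n/2}(\bF,\bv)(T)\in L^2$. Near the origin, its $L^2$ norms on the annuli $\lambda^{j+1}\leq|\by|\leq\lambda^j$ are all equal, so they vanish. Thus $(\bF,\bv)(T)$ is a polynomial near the origin. Being invariant under a dilation, it is constant there.

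If $\bF(T)$ is constant near the origin, then so is $\phi(T,r)$, which means $f(1)=0$. The function $\bv(T)=Q(\phi_t)\by$ is odd, so it vanishes if it is constant, and this gives $f'(1)=0$. By uniqueness for the profile equation, $f=0$ near $\eta=1$. By analyticity $f\equiv0$, which contradicts $f(0)=1$. This proves Theorem \ref{thm1}.\qed

\subsection{Proof of Theorem \ref{thm3}}
Let $(\bU,p)$ be the solution of Theorem \ref{thm1} for $n=n_0$. It is supported in the unit ball, so it extends to a $2\pi$-periodic solution. Write $\by=(\by',\by'')\in\R^{n_0}\times\R^{N-n_0}$. Then $\bx=\by+(\bU(t,\by'),0)$, with pressure $p(t,\by')$, is a periodic solution which blows up at time $T$.

If $N>n_0$, let $A_\lambda=\diag(\lambda I_{n_0},\lambda^{-n_0},1,\dots,1)$ and
\[
\bx=A_\lambda\by+\lambda(\bU(t,\by'),0),
\]
with pressure $\lambda^2p(t,\by')$. The Jacobian is $1$, and every term in the momentum equation is multiplied by $\lambda$. So this is again a solution. Its data are $\lambda$ times the previous ones, and it blows up at the same time $T$.\qed

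\end{document}
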